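\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{structuretheorem}[equation]{Structure Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}

\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\E}{\mathbb{E}}
\newcommand*{\dif}{\,\mathrm{d}}
\newcommand*{\inv}{^{-1}}
\newcommand*{\m}{\mathrm{m}}
\newcommand*{\AG}{\mathcal{G}}
\newcommand*{\TG}{\mathcal{T}}
\newcommand*{\Av}{\mathcal{A}}
\newcommand*{\K}{\mathcal{K}}
\newcommand*{\Tvec}{\mathbf{T}}
\newcommand*{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Norm-variation of multiple ergodic averages on amenable groups}
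\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove power-type bounds for the fluctuations in norm of polynomial and triangular multiple ergodic averages on amenable groups.
In particular, Walsh's nilpotent polynomial averages have finite $r$-variation in $L^2$ for some $r<\infty$.
For three commuting transformations we obtain every $r>2$, which is optimal up to the endpoint, and for $k\geq 3$ commuting transformations every $r>2^{k-2}$.
\end{abstract}
\maketitle

\section{Introduction}
Our starting point is Zorin-Kranich's extension of Walsh's convergence theorem \cite{Wal} to amenable groups.
\begin{theorem*}[\cite{ZK}]
Let $T_1,\dots,T_k$ be measurable maps from a locally compact amenable group $\AG$ to a group $\TG$ of automorphisms of a probability space $X$.
Assume that
\begin{enumerate}
\item[(P)] $\TG$ is nilpotent and the maps $T_i$ are polynomial, or
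\item[(T)] $T_i=S_1\cdots S_i$ for pairwise commuting antihomomorphisms $S_1,\dots,S_k$.\footnote{These notions are recalled in \S\ref{sec:complexity} and \S\ref{sec:triangular}.}
\end{enumerate}
Then for all $f_0,\dots,f_k\in L^\infty(X)$ the averages
\[
\Av_\Phi=\E_{g\in\Phi}\, f_0\, T_1(g)f_1\cdots T_k(g)f_k
\]
converge in $L^2(X)$ along every left F\o lner net, and all such nets give the same limit.
\end{theorem*}
There is no uniform rate in this theorem, and the quantitative statements in \cite{Wal,ZK} concern metastability.
Avigad and Rute \cite{AR} asked for uniform bounds on the number of $\epsilon$-jumps of the averages of Tao \cite{Tao} and Walsh.
For $\AG=\Z$ and $A_N=\Av_{\{1,\dots,N\}}$, a bound $O(\epsilon^{-r})$ follows from an estimate for the $r$-variation
\[
V^r=\sup_{N_0<N_1<\cdots}\Big(\sum_{l}\|A_{N_l}-A_{N_{l-1}}\|_2^r\Big)^{1/r}.
\]
For $k$ commuting transformations such estimates were proved with $r=2$ for $k=1$ by Jones, Ostrovskii, and Rosenblatt \cite{JOR} and for $k=2$ by Durcik, Kova\v{c}, \v{S}kreb, and Thiele \cite{DKST}.
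Durcik, Slav\'ikov\'a, and Thiele \cite{DST} obtained $r>4$ for $k=3$ and conjectured that $r=2$ works for every $k$.
The best result so far, $r>2^{k-1}$ for all $k\geq3$, is due to van Doorn, Durcik, Roos, Slav\'ikov\'a, and Thiele \cite{vDDRST}.
See also Towsner \cite{Tow} for jump bounds by nonstandard methods and Warren \cite{War} for single averages on amenable groups.
We know of no earlier variation estimate that covers all of Walsh's averages.

In this article we prove estimates of this kind in the full generality of \cite{ZK}, and we lower the exponent for commuting transformations.

The following conventions are in force throughout.
The symbol $\E$ denotes an average, on $\AG$ with respect to a left Haar measure $\m$.
Elements of $\TG$ are regarded as unitary operators on $L^2(X)$ that restrict to isometric algebra automorphisms of $L^\infty(X)$.
Maps into $\TG$ are Lusin measurable for the strong operator topology.
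The functions $f_i$ are real-valued and bounded by one; the general bounded case follows by multilinearity.
Constants implicit in $\lesssim$ and $O(\cdot)$ are absolute, and logarithms have base $2$.

A F\o lner sequence may repeat any two sets as often as it likes, so a uniform bound must involve a separation of scales.
We call a family $(\Phi_j,\Phi_j')_{j=1}^n$ of pairs of non-null compact subsets of $\AG$ \emph{$\delta$-separated} if
\[
\m(g\Psi\triangle\Psi)\leq\delta\,\m(\Psi)
\quad\text{whenever } i<j,\ g\in\Phi_i\cup\Phi_i',\ \Psi\in\{\Phi_j,\Phi_j'\},
\]
and we write $D_j=\Av_{\Phi_j}-\Av_{\Phi_j'}$.

\begin{theorem}\label{thm:main}
Let $n\geq2$ and let $(\Phi_j,\Phi_j')_{j=1}^n$ be $(2n)^{-6}$-separated.
\begin{enumerate}
\item\label{main:P} In case \textup{(P)} there is an integer $c$, depending only on $k$, the degrees of the $T_i$, and the nilpotency class of $\TG$, such that
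\[
\sum_{j=1}^n\|D_j\|_1\leq 6n^{1-2^{-c}}.
\]
\item\label{main:T} In case \textup{(T)} we have $\sum_{j=1}^n\|D_j\|_2^2\lesssim n^{1-2^{1-k}}$.
\item\label{main:Z} In case \textup{(T)}, if $\AG=\Z$, $k\geq3$, and all sets are intervals of positive integers, then
\[
\sum_{j=1}^n\|D_j\|_2^2\lesssim n^{1-2^{3-k}}\log^4 n.
\]
\end{enumerate}
\end{theorem}
This contains the convergence theorem above (see \S\ref{sec:separated}).
For the standard averages on $\Z$ no separation is needed.

\begin{theorem}\label{thm:variation}
Let $\AG=\Z$.
\begin{enumerate}
\item\label{var:P} In case \textup{(P)} we have $V^r\leq C(r,c)$ for every $r>2^{c+1}$.
\item\label{var:Z} Let $k\geq3$ and $T_i(g)=U_i^g$ with commuting $U_1,\dots,U_k\in\TG$. Then for $n\geq 2$ and $N_0<\dots<N_n$ we have
\[
\sum_{l=1}^n\|A_{N_l}-A_{N_{l-1}}\|_2^2\lesssim n^{1-2^{3-k}}\log^5 n,
\]
and $V^r\leq C(r,k)$ for every $r>2^{k-2}$.
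\end{enumerate}
\end{theorem}
Part~\eqref{var:P} answers the question of Avigad and Rute for Walsh's averages.
For $k=3$, part~\eqref{var:Z} gives every $r>2$, and no uniform bound holds for $r<2$.
We do not prove the full conjecture of \cite{DST}: the endpoint $r=2$ for $k=3$ and the range $2\leq r\leq2^{k-2}$ for $k\geq4$ remain open.
Also, like \cite{Wal,ZK} we treat bounded functions on probability spaces, whereas \cite{DST,vDDRST} allow $L^p$ functions on $\sigma$-finite spaces.

The proofs of Theorem~\ref{thm:main}\eqref{main:P} and \eqref{main:T} use Walsh's dual functions and his reduction of systems, in the form given in \cite{ZK}.
We replace his decomposition theorem by one application of the Cauchy--Schwarz inequality.
The saving in the exponent is halved at each step, as it is in \cite{DKT,vDDRST}.
For three transformations we avoid this loss.
We decompose two of the functions with respect to families of test functions that are nearly closed under multiplication by the third.
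These families come from a finite-dimensional relative of the noncommutative Doob inequality of Cuculescu \cite{Cuc} and Junge \cite{Jun}, which we prove from scratch.
Trace energies of a different kind were recently used to bound the triangular Hilbert transform \cite{OAI}; we do not use that result.

We first explain the Cauchy--Schwarz argument for a single function.

\section{The case of one function}\label{sec:one}
Fix a $\delta$-separated family.
Let $\psi_j$ be the difference, and $\nu_j$ the sum, of the normalized restrictions of $\m$ to $\Phi_j$ and $\Phi_j'$.
Thus $\psi_j$ has mass $0$, $\nu_j$ has mass $2$, and $|\psi_j|\leq\nu_j$.
If $u$ is a bounded function on $\AG$, possibly vector-valued, then
\begin{equation}\label{eq:sep}
\Big\|\int \big(u(gh)-u(h)\big)\dif\psi_j(h)\Big\|\leq2\delta\sup\|u\|
\qquad(i<j,\ g\in\Phi_i\cup\Phi_i'),
\end{equation}
and the same holds for $\nu_j$.

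\begin{proposition}
Let $T$ be an antihomomorphism, $\Delta_j=\int T(g)\dif\psi_j(g)$, and $\delta\leq1/n$.
Then $\sum_j\|\Delta_jf\|_2^2\leq8\|f\|_2^2$.
\end{proposition}
\begin{proof}
Since $T(g)T(gh)\inv=T(h)\inv$, inequality \eqref{eq:sep} gives $\|T(g)\Delta_j^*-\Delta_j^*\|\leq2\delta$ for $g\in\Phi_i\cup\Phi_i'$ and $i<j$.
Integrating against $\psi_i$ yields $\|\Delta_i\Delta_j^*\|\leq4\delta$.
Hence $\|\sum_j\Delta_j^*b_j\|_2^2\leq(4+4n\delta)\sum_j\|b_j\|_2^2$ for all $b_j\in L^2(X)$, which is the dual of the claim.
\end{proof}
With several functions the off-diagonal terms are no longer negligible, but they turn out to be differences of averages for a simpler system.

The exponent $2$ cannot be lowered, even for $k=1$.
Let $N_j=100^j$, rotate $(\R/\Z)^n$ by $(1/N_1,\dots,1/N_n)$, and let
\[
f(x)=\operatorname{Im}\prod_{j=1}^n\big(1+in^{-1/2}\cos2\pi x_j\big).
\]
Then $|f|\leq\sqrt e$, and the Fourier coefficient of $f$ at the $j$-th unit vector is $n^{-1/2}/2$.
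The average $A_{N_j}$ annihilates this frequency, while $A_{N_{j-1}}$ multiplies it by a number of modulus at least $1/2$.
So $V^r\geq n^{1/r-1/2}/4$.

\section{Separated families}\label{sec:separated}
Theorem~\ref{thm:main} implies the theorem of \cite{ZK}.
Indeed, if the latter failed, there would be $\epsilon>0$ and arbitrarily invariant pairs of sets whose averages are $\epsilon$ apart in $L^2$.
Choosing such pairs one after another we could form a $(2n)^{-6}$-separated family with $\|D_j\|_2\geq\epsilon$ for all $j\leq n$.
Since $\|D_j\|_2^2\leq2\|D_j\|_1$, this is impossible for large $n$.

On $\Z$ the separation can be removed at the cost of a logarithm.
\begin{lemma}\label{lem:intervals}
Let $\AG=\Z$ and $n\geq2$.
Suppose that $\sum_j\|D_j\|_2^2\leq Q$ for every $(2n)^{-6}$-separated family of at most $n$ pairs of intervals of positive integers.
Then for all $N_0<\dots<N_n$ we have
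\[
\sum_{l=1}^n\|A_{N_l}-A_{N_{l-1}}\|_2^2\lesssim1+Q\log n.
\]
\end{lemma}
\begin{proof}
Put $\beta_l=1-N_{l-1}/N_l$, $\Phi_l=(N_{l-1},N_l]$, and $\Phi_l'=[1,N_{l-1}]$, so that $A_{N_l}-A_{N_{l-1}}=\beta_lD_l$.
The indices with $\beta_l<1/n$ contribute at most $4/n$.
Group the others according to the interval $[2^t,2^{t+1})$ that contains $N_l$.
In each group $\sum\beta_l^2\leq\sum\beta_l\leq2$, since the first index contributes at most $1$ and so do all the later ones together.
It therefore suffices to bound $\sum_a\|D_{l_a}\|_2^2$, where $l_1<l_2<\cdots$ lie in distinct groups.
For $b\geq2$, both intervals with index $l_{a+b}$ have length at least $N_{l_{a+b-1}}/n\geq2^{b-2}N_{l_a}/n$.
For a suitable $b=O(\log n)$, each residue class of $a$ modulo $b$ thus gives a $(2n)^{-6}$-separated family.
\end{proof}

\section{Complexity}\label{sec:complexity}
We recall the definitions from \cite[\S4]{ZK}, which go back to \cite[\S4]{Wal}.
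A \emph{system} is a tuple $\Tvec=(T_0,\dots,T_k)$ of maps $\AG\to\TG$ with $T_0\equiv1$.
For $h\in\AG$ let
\[
\ip{T|S}_h(g)=T(g)T(gh)\inv S(gh),
\]
and let
\[
\Tvec_h^*=\big(T_0,\dots,T_{k-1},\ip{T_k|T_0}_h,\dots,\ip{T_k|T_{k-1}}_h\big).
\]
The systems of \emph{complexity at most $c$} are generated by three rules.
\begin{enumerate}
\item The system $(T_0)$ has complexity at most $0$.
\item If every $\Tvec_h^*$ has complexity at most $c-1$, then $\Tvec$ has complexity at most $c$.
\item If $\Tvec$ has complexity at most $c$, then so does every system whose members have the form $g\mapsto T(g)U$ with $T\in\Tvec$ and $U\in\TG$.
\end{enumerate}
A map $T$ is \emph{polynomial} of degree at most $d$ if any $d+1$ successive derivatives of the form $T\mapsto T(\cdot)\inv T(\cdot\,h)$ turn it into the constant $1$.
We need one result from \cite{ZK}.

\begin{theorem}[{\cite[\S4.2]{ZK}}]\label{thm:complexity}
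If $\TG$ is nilpotent and $T_1,\dots,T_k$ are polynomial, then $(T_0,\dots,T_k)$ has complexity at most $c$, where $c$ depends only on $k$, the degrees, and the nilpotency class.
\end{theorem}

\begin{proposition}\label{prop:complexity}
If $\Tvec$ has complexity at most $c$ and $(\Phi_j,\Phi_j')_{j=1}^n$ is $1/n$-separated, then $\sum_j\|D_j\|_1\leq6n^{1-2^{-c}}$.
\end{proposition}
\begin{proof}
Fix the family and let $W(\Tvec)$ be the supremum of $\sum_j\|D_j\|_1$ over all functions bounded by one.
It vanishes for $(T_0)$.
Rule (3) does not increase it, because every average for the new system is an average for the old one with other functions bounded by one.
We claim that
\begin{equation}\label{eq:recursion}
W(\Tvec)^2\leq12n+4n\sup_hW(\Tvec_h^*).
\end{equation}
The proposition follows by induction, since $12n+24n^{2-2^{1-c}}\leq36n^{2-2^{1-c}}$ for $c\geq1$.

Let $f_0^j=f_0\sgn D_j$ and $f_l^j=f_l$ for $1\leq l<k$, and define the dual functions
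\[
\phi_j=\int T_k(h)\inv\Big(\prod_{l<k}T_l(h)f_l^j\Big)\dif\psi_j(h).
\]
Then $|\phi_j|\leq2$ and $\sum_j\|D_j\|_1=\ip{f_k,\sum_j\phi_j}\leq\|\sum_j\phi_j\|_2$.
Let $i<j$ and $g\in\Phi_i\cup\Phi_i'$.
By \eqref{eq:sep},
\[
\Big\|T_k(g)\phi_j-\int\prod_{l<k}\ip{T_k|T_l}_h(g)f_l^j\dif\psi_j(h)\Big\|_\infty\leq\frac2n.
\]
We insert this into
\[
\ip{\phi_i,\phi_j}=\int\Big\langle\prod_{l<k}T_l(g)f_l^i,\ T_k(g)\phi_j\Big\rangle\dif\psi_i(g)
\]
and obtain
\[
|\ip{\phi_i,\phi_j}|\leq\int\|D_i^{j,h}\|_1\dif\nu_j(h)+\frac4n.
\]
Here $D_i^{j,h}$ is the $i$-th difference for the system $\Tvec_h^*$ and the functions $f_0,\dots,f_{k-1}$, $f_0^j,\dots,f_{k-1}^j$.
Neither the system nor these functions depend on $i$.
Hence $\sum_{i<j}|\ip{\phi_i,\phi_j}|\leq2\sup_hW(\Tvec_h^*)+4$ for each $j$.
Expanding $\|\sum_j\phi_j\|_2^2$ gives \eqref{eq:recursion}.
\end{proof}

\section{Triangular averages}\label{sec:triangular}
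In this section $T_l=S_1\cdots S_l$, where $S_a(gh)=S_a(h)S_a(g)$, and $S_a(g)$ commutes with $S_b(h)$ for $a\neq b$.
Then
\begin{equation}\label{eq:triangular}
T_k(g)T_k(gh)\inv=T_k(h)\inv
\quad\text{and}\quad
\ip{T_k|T_l}_h(g)=T_l(g)U_{l,h},
\end{equation}
where $U_{l,h}=(S_{l+1}(h)\cdots S_k(h))\inv$.
The first identity allows us to insert a weight into the preceding argument and so to stay in $L^2$.
For a fixed family let $Q_k$ be the supremum of $\sum_j\|D_j\|_2^2$ over all $f_0,\dots,f_k$ bounded by one.
In particular $Q_0=0$.

\begin{proposition}\label{prop:triangular}
If the family is $n^{-3}$-separated, then $Q_k\lesssim1+\sqrt{nQ_{k-1}}$.
\end{proposition}
\begin{proof}
We may assume that $f_0=1$ and $Q:=\sum_j\|D_j\|_2^2\geq1$.
Define
\[
\phi_j=\int T_k(h)\inv\Big(D_j\prod_{1\leq l<k}T_l(h)f_l\Big)\dif\psi_j(h),
\qquad
m_j=\int T_k(h)\inv(D_j^2)\dif\nu_j(h),
\]
and put $\Sigma_i=\sum_{j>i}\phi_j$ and $w_i=(Q+\sum_{j>i}m_j)^{1/2}$.
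We have $\phi_j^2\leq2m_j$, $\int_X m_j=2\|D_j\|_2^2$, and $Q=\ip{f_k,\Sigma_0}$.
The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:weighted}
Q^2\leq\int_Xw_0\int_X\frac{\Sigma_0^2}{w_0}\leq\sqrt{3Q}\int_X\frac{\Sigma_0^2}{w_0}.
\end{equation}
Since $w_{i-1}\geq w_i\geq\sqrt Q$, telescoping yields
\begin{equation}\label{eq:telescoped}
\int_X\frac{\Sigma_0^2}{w_0}
\leq\sum_i\int_X\frac{\phi_i^2+2\phi_i\Sigma_i}{w_i}
\leq4\sqrt Q+2\sum_i\ip{\phi_i,\Sigma_i/w_i}.
\end{equation}
Let $g\in\Phi_i\cup\Phi_i'$.
By \eqref{eq:sep} and \eqref{eq:triangular} we have $T_k(g)w_i^2=w_i^2+O(n^{-2})$ in $L^\infty$, hence also $T_k(g)(1/w_i)=1/w_i+O(n^{-2})$.
For the same reason, and because $\Sigma_i=O(n)$,
\[
T_k(g)\frac{\Sigma_i}{w_i}=\frac1{w_i}\sum_{j>i}\int \big(T_k(h)\inv D_j\big)\prod_{1\leq l<k}T_l(g)U_{l,h}f_l\dif\psi_j(h)+O(1/n).
\]
Let $D_i^h$ be the $i$-th difference for $T_1,\dots,T_{k-1}$ and the functions $f_l\cdot U_{l,h}f_l$.
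Then
\begin{align*}
\ip{\phi_i,\Sigma_i/w_i}
&=\int_X\frac{D_i}{w_i}\sum_{j>i}\int\big(T_k(h)\inv D_j\big)D_i^h\dif\psi_j(h)+O(1/n)\\
&\leq\int_X|D_i|\Big(\sum_j\int(D_i^h)^2\dif\nu_j(h)\Big)^{1/2}+O(1/n),
\end{align*}
by the Cauchy--Schwarz inequality in $(j,h)$ and the definition of $w_i$.
The sum over $i$ is at most $\sqrt{Q}\sqrt{2nQ_{k-1}}+O(1)$.
Now combine \eqref{eq:weighted} and \eqref{eq:telescoped}.
\end{proof}

\section{A finite model for three transformations}\label{sec:model}
The next result occupies us until \S\ref{sec:final}.
\begin{theorem}\label{thm:three}
Let $U_1,U_2,U_3\in\TG$ commute and $T_i(g)=U_i^g$.
For every $(2n)^{-6}$-separated family of $n\geq2$ pairs of intervals of positive integers we have $\sum_j\|D_j\|_2^2\lesssim\log^4n$.
\end{theorem}
We may assume $n\geq4$ and $f_0=1$.

\subsection{Scales}
Let $N_j=\max(\Phi_j\cup\Phi_j')$ and $N_0=1$.
Separation gives $|\Phi_j|,|\Phi_j'|\geq128n^6N_{j-1}$ for $j\geq2$.
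Discarding the first pair and appending a long pair of equal intervals, we may assume this for $j=1$ too.
Choose powers of two
\[
P\in[n^2,2n^2),\qquad L_j\in[PN_j,2PN_j),\qquad M_j=PL_{j-1}.
\]
Then $L_{j-1}\mid M_j\mid L_j$ and $|\Phi_j|,|\Phi_j'|\geq PM_j$.
An \emph{$L$-interval} is a set of the form $[aL,(a+1)L)$ with $a\in\Z$.
We shrink $\Phi_j$ and $\Phi_j'$ to the unions of the $M_j$-intervals that they contain, which changes $D_j$ by $O(1/P)$ in $L^\infty$.
From now on $\psi_j$ and $\nu_j$ are functions on $\Z$ that are constant on $M_j$-intervals and supported in $[0,N_j]$.

\subsection{Transference}
Let $Z=\Z/M\Z$ with $M$ a large multiple of $L_n$.
For $\omega\in X$ and $a\in[0,M)^3$ put $f_l^\omega(a)=U_1^{a_1}U_2^{a_2}U_3^{a_3}f_l(\omega)$, and view $f_l^\omega$ as a function on $Z^3$.
For almost every $\omega$ and all but a fraction $O(N_n/M)$ of the points $a$ we have
\[
\sum_g\psi_j(g)\prod_{l=1}^3f_l^\omega(a+ge_l)=U_1^{a_1}U_2^{a_2}U_3^{a_3}D_j(\omega).
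\]
Integrating in $\omega$ and letting $M\to\infty$, we see that it suffices to treat the coordinate shifts on $Z^3$.
Writing $a=(y,w,z)$ and $x=y+z+w+g$, the left-hand side becomes
\[
\sum_{x\in Z}\psi_j(x-y-z-w)F(x,z,w)H(x,y,z)G(x,y,w)
\]
with $F,G,H$ bounded by one.

Let $x_j$ be the left endpoint of the $L_{j-1}$-interval containing $x$.
Let $J_j(y)$ be the $M_j$-interval containing $y$, and let $y_j,z_j$ be the left endpoints of $J_j(y),J_j(z)$.
Define
\[
\kappa_j(x,y,z,w)=\psi_j(x_j-y_j-z_j-w),\qquad
\K_j[f](y,z,w)=\sum_x\kappa_j\,f(x,y,z,w).
\]
Since $\sum_x|\kappa_j-\psi_j(x-y-z-w)|=O(1/P)$, Theorem~\ref{thm:three} reduces to
\begin{equation}\label{eq:goal}
\sum_{j=1}^n\|\K_j[FGH]\|^2\lesssim\log^4n.
\end{equation}
Here and below $\|\cdot\|$ is the $L^2$ norm for the uniform probability measure.
Auxiliary functions may take values in finite-dimensional Euclidean spaces, and $(\zeta,\zeta')$ denotes concatenation of vectors.
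The model is symmetric under exchanging $y$ with $z$ and $F$ with $G$.

\subsection{The kernel}
Let $E_j$ denote averaging in $x$ over $L_j$-intervals.
For fixed $(y,z,w)$, the function $\kappa_j$ is supported in $x\in y_j+z_j+w+[0,2N_j]$.
We call $(y,z,w)$ \emph{$j$-regular} if this set lies in one $L_j$-interval and if, for every $i>j$, the residues of $y$ and $z$ modulo $M_i$ lie in $[2L_{i-1},M_i-2L_{i-1})$.
The points that are not $j$-regular have measure $O(n/P)=O(1/n)$.
Regularity is unaffected when $y$ moves in $J_j(y)$ or $z$ moves in $J_j(z)$.
For multiples $t$ of $M_j$ put
\[
p_j(t)=M_j\big(\nu_j(t)+\nu_j(t+M_j)\big),\qquad\text{so that}\quad\sum_tp_j(t)=4.
\]

\begin{lemma}\label{lem:kernel}
The following statements hold, and so do those obtained by exchanging $y$ and $z$.
\begin{enumerate}
\item\label{k:mass} We have $\sum_x\kappa_j=0$, and the sum of $|\kappa_j|$ over any one of its four variables is at most $2$.
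\item\label{k:cs} We have $|\K_j[f]|^2\leq2\sum_x|\kappa_j|\,|E_{j-1}f|^2$. At $j$-regular points $E_{j-1}$ may be replaced by $E_{j-1}-E_j$.
\item\label{k:single} If $E_{j-1}\eta^2\leq1$ and $h$ is independent of one of $y,z,w$, then $\|\K_j[\eta h]\|^2\leq4\|h\|^2$.
\item\label{k:label} If $(y,z,w)$ is $j$-regular, $\kappa_j(x,y,z,w)\neq0$, and $i>j$, then $x_i-z-w\in J_i(y)$.
\item\label{k:shift} For $f\geq0$ we have
\[
\E_{y,z,w}\sum_x|\kappa_j|f\leq\sum_tp_j(t)\,\E_{x,z,w}\,\E_{y\in J_j(x_j-z-w-t)}f.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Part~\eqref{k:mass} holds because $\psi_j$ is constant on $M_j$-intervals and $L_{j-1}\mid M_j$.
Parts~\eqref{k:cs} and \eqref{k:single} follow from \eqref{k:mass} and the Cauchy--Schwarz inequality.
Here we use that $\kappa_j$ is constant in $x$ on $L_{j-1}$-intervals, and that at regular points $E_jf$ is constant on the support of $\kappa_j$.
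In \eqref{k:label} we have $|x-y-z-w|\leq4N_j\leq L_j$, so $x_i-z-w$ is within $2L_{i-1}$ of $y$.
Finally, if $y\in J_j(x_j-z-w-t)$, then $x_j-y_j-z_j-w\in t+[0,2M_j)$, so $|\kappa_j|\leq p_j(t)/M_j$.
Summing over $y$ gives \eqref{k:shift}.
\end{proof}

\section{Majorants for covariances}\label{sec:majorant}
A sequence $\zeta=(\zeta_i)_{i=1}^n$ of vector-valued functions of $(x,y,z)$ is \emph{$y$-adapted} if each $\zeta_i$ is constant in $y$ on $M_i$-intervals.
We write $\zeta_{>j}=(\zeta_i)_{i>j}$ and $\|\zeta\|^2=\sum_i\|\zeta_i\|^2$, and we eliminate $y$ by setting
\[
\tilde\zeta_i(x,z,w)=\zeta_i(x,x_i-z-w,z).
\]
Then $\|\tilde\zeta_i\|=\|\zeta_i\|$.
By Lemma~\ref{lem:kernel}\eqref{k:label},
\begin{equation}\label{eq:consistent}
\tilde\zeta_{>j}=\zeta_{>j}\quad\text{on the support of $\kappa_j$ at $j$-regular points.}
\end{equation}
For a scalar function $\eta(x,z,w)$ let
\begin{align*}
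\partial_j(\eta;\zeta)
&=\|E_{j-1}(\eta\tilde\zeta_{>j-1})\|^2-\|E_j(\eta\tilde\zeta_{>j})\|^2\\
&=\|(E_{j-1}-E_j)(\eta\tilde\zeta_{>j})\|^2+\|E_{j-1}(\eta\tilde\zeta_j)\|^2.
\end{align*}
Exchanging $y$ and $z$ gives the corresponding notions for $z$-adapted sequences.
The next proposition bounds a bilinear difference by these telescoping quantities, with a sequence that does not depend on $\eta$.

\begin{proposition}\label{prop:majorant}
Let $h$ be a vector-valued function of $(x,y,z)$ and $1\leq m\leq n$.
There are a $y$-adapted sequence $\xi$, with $\xi_i=0$ for $i>m$ and $\|\xi\|^2\leq\|h\|^2/2$, and sets $\mathcal E_j\subset Z^3$ of measure at most $n^{-2}\|h\|^2$, with the following property.
If $j\leq m$ and $\eta(x,z,w)$ satisfies $E_{j-1}\eta^2\leq1$, then
\[
\|1_{\Omega}\,\K_j[\eta h]\|^2\lesssim(\log n)^2\,\partial_j(\eta;\xi)+n^{-5},
\]
where $\Omega$ is the set of $j$-regular points outside $\mathcal E_j$.
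\end{proposition}

We prepare the proof with some linear algebra.
For a vector-valued function $\zeta$ on an interval $I$, let $B_\zeta$ be the positive semidefinite operator on $L^2(I)$ given by
\[
\ip{\lambda,B_\zeta\lambda}=|\E_I\lambda\zeta|^2.
\]
Then $B_{(\zeta,\zeta')}=B_\zeta+B_{\zeta'}$ and $\tr B_\zeta=\E_I|\zeta|^2$.
Every positive semidefinite operator equals $B_\zeta$ for some $\zeta\colon I\to\R^{|I|}$.
For $s>0$, regularized least squares gives
\begin{equation}\label{eq:ridge}
e_s(h,\zeta;I):=\min_C\Big(\E_I|h-C\zeta|^2+s\|C\|_{\mathrm{HS}}^2\Big)=s\tr\big(B_h(B_\zeta+s)\inv\big),
\end{equation}
where $C$ ranges over constant matrices.
The optimal residual $h-C\zeta$ is $s(B_\zeta+s)\inv h$, with the operator acting on each coordinate.

Put $\tau=n^{-5}$ and $\mathcal S=\{\tau,2\tau,\dots,2^{\ell-1}\tau\}$, where $\ell=O(\log n)$ is minimal with $2^{\ell-1}\tau\geq n^2$.

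\begin{lemma}\label{lem:matrix}
Let $R,B\geq0$ be operators on a finite-dimensional Hilbert space and let $\gamma(B)=\sum_{s\in\mathcal S}s\tr(R(B+s)\inv)$.
There is $W\geq0$ such that $\tr W\leq\gamma(B)-\gamma(B+W)$ and, if $\tr R\leq n^2$,
\[
R\leq8(\ell+1)(B+W+\tau).
\]
\end{lemma}
\begin{proof}
Let $W\geq0$ minimize $\tr W+\gamma(B+W)$ and put $B'=B+W$.
Comparison with $W=0$ gives the first claim.
The derivative at the minimum in every positive semidefinite direction is nonnegative, so
\[
\sum_{s\in\mathcal S}s(B'+s)\inv R(B'+s)\inv\leq1.
\]
In particular $R\leq(B'+s)^2/s$ for every $s\in\mathcal S$.
Split the spectrum of $B'$ into $[0,\tau]$, the intervals $(s/2,s]$ for $s\in\mathcal S\setminus\{\tau\}$, and $(\max\mathcal S,\infty)$.
If $\lambda$ lies in one of the first $\ell$ spectral subspaces and $s$ is the corresponding right endpoint, then
\[
\ip{\lambda,R\lambda}\leq4s\|\lambda\|^2\leq8\ip{\lambda,(B'+\tau)\lambda}.
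\]
In the last subspace $\ip{\lambda,R\lambda}\leq n^2\|\lambda\|^2\leq\ip{\lambda,B'\lambda}$.
A general vector has $\ell+1$ spectral components, and the Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:majorant}]
We put $\zeta_i=0$ for $i>m$ and construct $\zeta_j=(\zeta_j',\zeta_j'')$ for $j=m,m-1,\dots,1$.
Their size is controlled by
\[
\Gamma_j=\sum_{s\in\mathcal S}\E_{I,y,z}\,e_s\big(h(\cdot,y,z),\zeta_{>j}(\cdot,y,z);I\big),
\]
where $I$ ranges over the $L_j$-intervals.
Note that $\Gamma_m=\ell\|h\|^2$ and $\Gamma_0\geq0$.

Fix an $L_j$-interval $I$, an $M_j$-interval $J$, and $z$.
On $L^2(I)$ let $R=\E_{y\in J}B_{h(\cdot,y,z)}$ and $B=B_{\zeta_{>j}(\cdot,y,z)}$; the latter does not depend on $y\in J$.
Take $W$ from Lemma~\ref{lem:matrix} and define $\zeta_j'$ on $I\times J\times\{z\}$, independently of $y$, so that $B_{\zeta_j'}=W$.
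With $B'=B+W$ split
\[
h=h'+r,\qquad h'=B'(B'+\tau)\inv h,\qquad r=\tau(B'+\tau)\inv h.
\]
If $\tr R\leq n^2$, then conjugating the inequality of Lemma~\ref{lem:matrix} by $B'(B'+\tau)\inv$ gives
\begin{equation}\label{eq:coarse}
\E_{y\in J}B_{h'}\leq8(\ell+1)B'.
\end{equation}
Next, for each $L_{j-1}$-interval $I'\subset I$ let $R'=\E_{y\in J}B_{r|_{I'}}$, an operator on $L^2(I')$.
Define $\zeta_j''$ on $I'\times J\times\{z\}$, independently of $y$, so that $B_{\zeta_j''}$ is the positive part $W'$ of $R'-\tau$.
Thus
\begin{equation}\label{eq:fine}
R'\leq B_{\zeta_j''}+\tau.
\end{equation}

We claim that $\|\zeta_j\|^2\leq\Gamma_j-\Gamma_{j-1}$.
By Lemma~\ref{lem:matrix} and \eqref{eq:ridge}, appending $\zeta_j'$ lowers $\Gamma_j$ by at least $\|\zeta_j'\|^2$.
Passing to the subintervals $I'$ and appending $\zeta_j''$ increases none of the $\ell$ terms, because the optimal matrix $C$ for $I$ can be reused on each $I'$.
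For $s=\tau$ the residual of this matrix is $r$, and we may approximate it further by $\zeta_j''$.
On average over $y\in J$ this replaces $\E_{I'}|r|^2$, whose mean is $\tr R'$, by
\[
\tau\tr\big(R'(W'+\tau)\inv\big)=\tr R'-\tr W'.
\]
So we gain a further $\|\zeta_j''\|^2$, and the claim follows.
Summing over $j$ gives $\|\zeta\|^2\leq\ell\|h\|^2$.

Let $\zeta_j^t(x,y,z)=\zeta_j(x,y-t,z)$ for multiples $t$ of $M_j$, and define
\[
\xi_j=(10\ell)^{-1/2}\Big(\zeta_j,\big(p_j(t)^{1/2}\zeta_j^t\big)_t\Big).
\]
This sequence is $y$-adapted and $\|\xi\|^2\leq\|h\|^2/2$.
To a point $(y,z,w)$ we attach the $L_j$-interval $I$ containing $y_j+z_j+w$ and the interval $J=J_j(y)$.
Let $\mathcal E_j$ consist of the points for which $\tr R=\E_{I\times J}|h(\cdot,\cdot,z)|^2$ exceeds $n^2$.
Since $I$ is uniformly distributed as $w$ varies, Markov's inequality bounds the measure of $\mathcal E_j$ by $n^{-2}\|h\|^2$.

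Let $(y,z,w)\in\Omega$.
Neither this condition nor the function $x\mapsto\kappa_j\eta$, which is supported in $I$, changes when $y$ moves in $J$.
Testing \eqref{eq:coarse} on this function and using \eqref{eq:consistent} we obtain
\[
\E_{y\in J}|\K_j[\eta h']|^2\lesssim\ell\,|\K_j[\eta\tilde\zeta_{>j}]|^2+\ell\,|\K_j[\eta\zeta_j']|^2.
\]
Lemma~\ref{lem:kernel}\eqref{k:cs}, inequality \eqref{eq:fine}, and the bound $E_{j-1}\eta^2\leq1$ give
\[
\E_{y\in J}|\K_j[\eta r]|^2\leq2\sum_x|\kappa_j|\big(|E_{j-1}(\eta\zeta_j'')|^2+\tau\big).
\]
We add these bounds, integrate, and apply Lemma~\ref{lem:kernel}\eqref{k:mass} and \eqref{k:cs}.
The result is
\[
\|1_\Omega\K_j[\eta h]\|^2\lesssim\ell\,\|(E_{j-1}-E_j)(\eta\tilde\zeta_{>j})\|^2+\ell\,\E_{y,z,w}\sum_x|\kappa_j|\,|E_{j-1}(\eta\zeta_j)|^2+\tau.
\]
Since $x_j$ is constant on $L_{j-1}$-intervals, Lemma~\ref{lem:kernel}\eqref{k:shift} bounds the middle term by $\ell\sum_tp_j(t)\|E_{j-1}(\eta\tilde\zeta_j^t)\|^2$.
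Altogether the right-hand side is at most $10\ell^2\partial_j(\eta;\xi)+\tau$.
\end{proof}
It was essential that $h$ does not depend on $w$.
For four transformations $H$ would be a product of two functions that together involve all the variables, and the argument stops there.

\section{The structure theorem}\label{sec:structure}
We now iterate Proposition~\ref{prop:majorant}, alternating between $y$ and $z$.
This produces test functions for $F$ and for $G$, each of which controls $H$ times the other.
Given vector-valued functions $\Xi_j^F(x,z,w)$ and $\Xi_j^G(x,y,w)$ for $0\leq j\leq n$, we write
\[
q_j^F(v)=\|E_j(v\,\Xi_j^F)\|^2,\qquad \partial_j^F=q_{j-1}^F-q_j^F,
\]
and similarly for $G$.

\begin{proposition}\label{prop:tests}
There are functions $\Xi_j^F,\Xi_j^G$ and sets $\Omega_j$ of $j$-regular points, with complements of measure $O(1/n)$, such that the following holds.
\begin{enumerate}
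\item\label{t:size} For $f\in\{F,G\}$, the function $\Xi_{j-1}^f$ arises from $\Xi_j^f$ by appending coordinates, and $\|\Xi_0^f\|^2\leq2n$. In particular $\partial_j^f\geq0$.
\item\label{t:start} If $v(x,y,w)$ satisfies $E_{j-1}v^2\leq1$, then $\|\K_j[vFH]\|^2\leq8\partial_j^G(v)+8/n$.
\item\label{t:closed} If $v(x,z,w)$ satisfies $E_{j-1}v^2\leq1$, then
\[
\|1_{\Omega_j}\K_j[vH\,\Xi_j^G]\|^2\lesssim(\log n)^2\,\partial_j^F(v)+1/n.
\]
The same holds with $(y,F)$ and $(z,G)$ exchanged.
\end{enumerate}
\end{proposition}
\begin{proof}
We start with the functions needed for \eqref{t:start}.
Fix $j$ and let $z^*$ be the left endpoint of $J_j(x_j-y-w)$.
For $e\in Z$ put
\[
a_e(x,y,w)=F(x,z^*+e,w)H(x,y,z^*+e).
\]
Let $e=t'-t$ be random, where $t$ has law $p_j/4$ and $t'$ is independent and uniform in $[0,M_j)$.
Lemma~\ref{lem:kernel}\eqref{k:cs} and \eqref{k:shift} give
\[
\|\K_j[vFH]\|^2\leq8\,\E_e\|E_{j-1}(va_e)\|^2.
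\]
For each $L_{j-1}$-interval and each $(y,w)$, the operator $B_{a_e}$ has Hilbert--Schmidt norm at most one.
The mean of $n^2$ independent copies therefore differs from $\E_eB_{a_e}$ by at most $1/n$ in expected Hilbert--Schmidt norm.
We fix a sample $(e_\theta)_{\theta\in\Theta_j}$, $|\Theta_j|=n^2$, for which this bound holds on average over the intervals and $(y,w)$.
Then $E_{j-1}v^2\leq1$ implies
\begin{equation}\label{eq:sample}
\|\K_j[vFH]\|^2\leq8\sum_{\theta\in\Theta_j}\|E_{j-1}(va_{e_\theta}/n)\|^2+8/n.
\end{equation}
We take the index sets $\Theta_j$ to be disjoint, so there are $n^3$ indices in all.
For $\theta\in\Theta_i$ put
\[
u_\theta(x,z,w)=F(x,z_i+e_\theta,w),\qquad u_\theta^*(x,y,w)=u_\theta(x,x_i-y-w,w).
\]
Let $\xi^{\theta,0}$ be the $z$-adapted sequence whose only nonzero term is
\[
\xi^{\theta,0}_i(x,y,z)=n\inv H(x,y,z_i+e_\theta).
\]
Thus $u_\theta^*\tilde\xi_i^{\theta,0}=a_{e_\theta}/n$.

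For $0\leq b<b_0:=\lceil2\log n\rceil$ and $\theta\in\Theta_i$, let $\xi^{\theta,b+1}$ be the sequence given by Proposition~\ref{prop:majorant} with $m=i$ and $h=H\xi^{\theta,b}$, where $\xi^{\theta,b}$ stands for the concatenation of all its terms.
We use the proposition as stated for even $b$, and with $y$ and $z$ exchanged for odd $b$.
Then $\|\xi^{\theta,b}\|^2\leq2^{-b}n^{-2}$, so $\sum_{\theta,b}\|\xi^{\theta,b}\|^2\leq2n$.
Define
\[
\Xi_j^F=\big(u_\theta\,\tilde\xi^{\theta,b}_{>j}\big)_{\theta,\ b\text{ odd}},\qquad
\Xi_j^G=\big(u_\theta^*\,\tilde\xi^{\theta,b}_{>j}\big)_{\theta,\ b\text{ even}}.
\]
Let $\Omega_j$ consist of the $j$-regular points outside all the sets $\mathcal E_j$ produced along the way.
These sets have total measure at most $2/n$.
Property~\eqref{t:size} is clear, and \eqref{t:start} follows from \eqref{eq:sample}.

For \eqref{t:closed}, note that only indices $\theta\in\Theta_i$ with $i>j$ contribute to $\Xi_j^G$.
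For these we have $u_\theta^*=u_\theta$ and $\tilde\xi_{>j}^{\theta,b}=\xi_{>j}^{\theta,b}$ on the support of $\kappa_j$ at points of $\Omega_j$, by Lemma~\ref{lem:kernel}\eqref{k:label}.
Hence
\[
\|1_{\Omega_j}\K_j[vH\,\Xi_j^G]\|^2\leq\sum_{i>j}\sum_{\theta\in\Theta_i}\sum_{b\text{ even}}\|1_{\Omega_j}\K_j[(vu_\theta)(H\xi^{\theta,b})]\|^2.
\]
By Proposition~\ref{prop:majorant}, a term with $b<b_0$ is $\lesssim(\log n)^2\partial_j(vu_\theta;\xi^{\theta,b+1})+n^{-5}$.
The quantities $\partial_j(vu_\theta;\xi^{\theta,b+1})$ sum to at most $\partial_j^F(v)$, and there are $O(n^3\log n)$ terms.
By Lemma~\ref{lem:kernel}\eqref{k:single}, the terms with $b=b_0$ contribute at most $4n2^{-b_0}\leq4/n$.
The other half of \eqref{t:closed} is proved in the same way, with odd $b$ and $\eta=vu_\theta^*$.
\end{proof}

The test functions determine a decomposition into a structured part $\sigma$ and a remainder $v$ at every scale.
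Its slow dependence on the scale is an energy increment statement.

\begin{structuretheorem}\label{thm:structure}
Let $f\in\{F,G\}$ and $s>0$.
There are decompositions $f=\sigma_j+v_j$, $0\leq j\leq n$, into functions of the same variables as $f$, such that
\begin{enumerate}
\item\label{s:bounded} $E_j\sigma_j^2\leq1$ and $E_jv_j^2\leq1$;
\item\label{s:structured} $\sigma_j=\sqrt s\,c_j\cdot\Xi_j^f$, where $|c_j|\leq1$ and $c_j$ is constant in $x$ on $L_j$-intervals;
\item\label{s:slow} $\sum_{j=1}^n\big(s\,\partial_j^f(v_{j-1})+\|v_{j-1}-v_j\|^2\big)\leq1$.
\end{enumerate}
\end{structuretheorem}
\begin{proof}
Let $v_j$ minimize $\Psi_j(v)=\|f-v\|^2+sq_j^f(v)$.
This problem splits over the $L_j$-intervals $I$ and the values of the other two variables.
On $L^2(I)$, with $B=B_{\Xi_j^f}$, the solution is $v_j=(1+sB)\inv f$ and $\sigma_j=sBv_j$.
Since $|f|\leq1$, this gives \eqref{s:bounded}.
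It also gives \eqref{s:structured} with $c_j=\sqrt s\,E_j(v_j\Xi_j^f)$, because $|c_j|^2=\E_Iv_j\sigma_j\leq1$.
Finally, $\Psi_j$ is quadratic and minimal at $v_j$, so
\[
\Psi_{j-1}(v_{j-1})=s\,\partial_j^f(v_{j-1})+\Psi_j(v_{j-1})\geq s\,\partial_j^f(v_{j-1})+\|v_{j-1}-v_j\|^2+\Psi_j(v_j).
\]
All the minimal values lie in $[0,1]$, and \eqref{s:slow} follows by summation.
\end{proof}

\section{Variation of the averages}\label{sec:final}
\begin{proof}[Proof of Theorem~\ref{thm:three}]
We have to show \eqref{eq:goal}.
Since $|\K_j[FGH]|\leq2$, the complements of the sets $\Omega_j$ contribute $O(1)$.
For a sequence of functions $(\alpha_j)_{j=1}^n$ define the seminorm
\[
\mathcal N(\alpha_j)=\Big(\sum_{j=1}^n\|1_{\Omega_j}\K_j[\alpha_jH]\|^2\Big)^{1/2}.
\]
It remains to prove that $\mathcal N(FG)\lesssim\log^2n$.
For $a\geq0$ let $f=\sigma_j^{f,a}+v_j^{f,a}$ be the decomposition of Theorem~\ref{thm:structure} with $s=2^{-a}$.
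We claim that
\begin{equation}\label{eq:key}
\mathcal N\big(v_{j-1}^{F,a}\,\sigma_{j-1}^{G,a'}\big)+\mathcal N\big(\sigma_{j-1}^{F,a'}\,v_{j-1}^{G,a}\big)\lesssim\log n
\qquad\text{if } a'\geq a-1.
\end{equation}
By symmetry it suffices to treat the first term.
Write
\[
\sigma_{j-1}^{G,a'}=\sigma_j^{G,a'}+\big(v_j^{G,a'}-v_{j-1}^{G,a'}\big).
\]
The bracket contributes at most $2$, by Lemma~\ref{lem:kernel}\eqref{k:single} and Theorem~\ref{thm:structure}\eqref{s:bounded} and \eqref{s:slow}.
At points of $\Omega_j$, the coefficient $c_j$ of $\sigma_j^{G,a'}$ is constant on the support of $\kappa_j$.
Proposition~\ref{prop:tests}\eqref{t:closed} therefore gives
\begin{align*}
\|1_{\Omega_j}\K_j[v_{j-1}^{F,a}\sigma_j^{G,a'}H]\|^2
&\leq2^{-a'}\|1_{\Omega_j}\K_j[v_{j-1}^{F,a}H\,\Xi_j^G]\|^2\\
&\lesssim(\log n)^2\,2^{-a}\partial_j^F(v_{j-1}^{F,a})+1/n.
\end{align*}
Summing over $j$ with Theorem~\ref{thm:structure}\eqref{s:slow} proves \eqref{eq:key}.

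Let $a_0=\lceil2\log n\rceil$.
Suppressing the subscript $j-1$, we have the telescoping identity
\begin{multline*}
FG=Fv^{G,0}+v^{F,0}\sigma^{G,0}+\sigma^{F,a_0}\sigma^{G,a_0}\\
+\sum_{a=0}^{a_0-1}\Big(\big(v^{F,a+1}-v^{F,a}\big)\sigma^{G,a}+\sigma^{F,a+1}\big(v^{G,a+1}-v^{G,a}\big)\Big).
\end{multline*}
Proposition~\ref{prop:tests}\eqref{t:start} and Theorem~\ref{thm:structure}\eqref{s:slow} give $\mathcal N(Fv^{G,0})^2\leq16$.
By Theorem~\ref{thm:structure}\eqref{s:structured} and Proposition~\ref{prop:tests}\eqref{t:size} we have $\|\sigma^{G,a_0}\|^2\leq2/n$, so Lemma~\ref{lem:kernel}\eqref{k:single} gives $\mathcal N(\sigma^{F,a_0}\sigma^{G,a_0})^2\leq8$.
The remaining $O(\log n)$ products are covered by \eqref{eq:key}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part~\eqref{main:P} follows from Theorem~\ref{thm:complexity} and Proposition~\ref{prop:complexity}.
For the other parts let $C_1\geq1$ be the constant in Proposition~\ref{prop:triangular}.
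If $C\geq4C_1^2$, $0<\vartheta\leq1$, and $\Lambda\geq1$, then that proposition shows that
\[
Q_{k-1}\leq Cn^{1-\vartheta}\Lambda\quad\text{implies}\quad Q_k\leq Cn^{1-\vartheta/2}\Lambda.
\]
Starting from $Q_1\leq C_1$ we obtain \eqref{main:T}.
On $\Z$ the maps in case (T) are powers of commuting automorphisms, so Theorem~\ref{thm:three} gives $Q_3\lesssim\log^4n$.
Starting from this bound we obtain \eqref{main:Z}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:variation}]
Commuting automorphisms $U_i$ fall under case (T), with $S_i(g)=(U_{i-1}\inv U_i)^g$ and $U_0=1$.
Put $\rho=2^{c+1}$ in part~\eqref{var:P} and $\rho=2^{k-2}$ in part~\eqref{var:Z}.
Theorem~\ref{thm:main}, the inequality $\|D_j\|_2^2\leq2\|D_j\|_1$, and Lemma~\ref{lem:intervals} give
\[
\sum_{l=1}^n\|A_{N_l}-A_{N_{l-1}}\|_2^2\lesssim n^{1-2/\rho}\log^5n
\]
for all $n\geq2$ and $N_0<\dots<N_n$.
Let $d_1\geq d_2\geq\cdots$ be the norms of the increments along a finite increasing sequence, in decreasing order.
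The first $m$ of them occur among the increments along a subsequence with at most $2m$ terms.
Hence $md_m^2\lesssim m^{1-2/\rho}\log^5(2m)$, and $\sum_md_m^r$ is bounded in terms of $r$ and $\rho$ whenever $r>\rho$.
\end{proof}

\end{document}
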